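\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\add}{add}
\def\m{\mathfrak m}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\cO{\mathcal O}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
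\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cM{\mathcal M}
\def\cP{\mathcal P}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\cY{\mathcal Y}
\def\sHom{\mathcal Hom}
\def\sEnd{\mathcal End}
\def\sExt{\mathcal Ext}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title[Small Cohen--Macaulay modules in mixed characteristic]{Small Cohen--Macaulay modules over log canonical threefolds of mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Hochster's small Cohen--Macaulay conjecture for three-dimensional log canonical singularities of mixed or positive characteristic, provided that the residue field is perfect of characteristic $p>19$ and the canonical index is prime to $p$. The singularities need not be isolated, and their second local cohomology can be arbitrarily large. As a consequence we obtain a perfectoid analogue of Schoutens' theorem on F-pure rings. In the main case, the module is built from the Frobenius map of the exceptional divisor of a dlt model, and is then extended through all infinitesimal neighborhoods of that divisor.
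\end{abstract}

\maketitle

\section{Introduction}

All rings in this paper are commutative and Noetherian. A \emph{small Cohen--Macaulay module} over a local ring $(R,\m,k)$ is a nonzero finitely generated module whose depth equals $\dim R$. Hochster \cite{Hoc73} conjectured that every complete local domain has one. This is easy in dimension at most two. In dimension three it was recently disproved for rings containing $\mathbb C$, first in graded form by Anghel \cite{Ang26a} and then in \cite{OAI26}; see also \cite{Che26} and the survey \cite{Ang26b}. The problem is now to decide which singularities carry such modules.

The main positive results in dimension three rely on the Frobenius map. They cover graded rings of characteristic $p$, by Hartshorne, Hochster and Peskine--Szpiro (see \cite{ST}), and F-pure rings, by Schoutens \cite{Sch17}. Much less is known in mixed characteristic, which is the case that motivated the conjecture. There one has results for special radical extensions of regular rings, beginning with Katz \cite{Kat99}, and criteria for rings with very restricted local cohomology, such as quasi-Gorenstein rings with $H^2_\m(R)\cong k$ \cite{ST,Xie23,Xie26}. We settle the conjecture for the natural counterpart of F-pure rings, under a tameness hypothesis.

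\begin{Theorem}\label{main}
Let $(R,\m,k)$ be a complete normal local domain of dimension three, of mixed or positive characteristic, with $k$ perfect of characteristic $p>19$. Suppose that $R$ is log canonical and that the index of $K_R$ is prime to $p$. Then $R$ has a small Cohen--Macaulay module.
\end{Theorem}

After a reduction to the case $K_R\sim0$, the proof is governed by the union $E$ of those exceptional divisors of a dlt model which lie over the closed point. The results are as follows.

\begin{enumerate}
\item If $E$ is empty, or $H^1(E,\cO_E)=0$, or the model has no triple point, then there is a small Cohen--Macaulay module of rank one. See \ref{empty}, \ref{regular} and \ref{notriple}.

\item In the remaining case $\chi(\cO_E)$ can be arbitrarily negative, so twisting by a numerically trivial line bundle cannot remove the cohomology. The ring $R$ need not have a Frobenius map, but $E$ does. We turn the cokernel of this map into a vector bundle on a root stack, and show that the bundle extends to the whole model. See \ref{rdp}, \ref{nosections} and \ref{triple}.

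\item The theorem applies to perfectoid pure rings that are normal and $\Q$-Gorenstein of index prime to $p$. It also applies to isolated singularities of mixed characteristic for which $H^2_\m(R)$ has any prescribed even length. See \ref{perfd} and \ref{example}.
\end{enumerate}

Several ideas come from earlier work. The use of the cokernel of a split Frobenius map is due to Schoutens \cite{Sch17}. The depth of a log canonical singularity is related to the cohomology of its exceptional divisor in \cite{Chou}, and to wild fibers in \cite{ABP}. We prove vanishing on a dlt model one divisor at a time, as in \cite{BK23,Arv}, and on surfaces by logarithmic lifting, as in \cite{Kaw}. The examples are derived from those of Koll\'ar \cite{Kol11}. We do not treat small primes, indices divisible by $p$, or pairs with a boundary.

In Section 2 we construct the model and prove vanishing theorems on it. Section 3 sets up the root stacks. Statements (1) and (2) are proved in Sections 4 and 5. Section 6 contains the proof of Theorem \ref{main}, statement (3) and some questions.

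\section{Basic properties of a dlt model}

In this section we reduce Theorem \ref{main} to a vanishing problem on a partial resolution. We follow the terminology of \cite{Kol13}.

\begin{Lemma}\label{reduction}
It suffices to prove Theorem \ref{main} when $k$ is algebraically closed and $K_R\sim0$.
\end{Lemma}
\begin{proof}
Choose a complete regular local subring $A\subseteq R$ with residue field $k$ over which $R$ is finite. Let $A'$ be the completion of its strict henselization $A^{sh}$. The map $R\to R'=R\otimes_AA'$ is regular, so $R'$ satisfies the hypotheses of the theorem. A small Cohen--Macaulay $R'$-module is free over $A'$, and so gives an $A$-algebra map $R\to\operatorname{Mat}_n(A')$. Such maps are the points of an $A$-scheme of finite type. By Artin approximation for excellent henselian rings \cite{Pop86}, this scheme has a point over $A^{sh}$, hence over a finite \'etale extension $A_1$ of $A$. Then $A_1^n$ is a small Cohen--Macaulay $R$-module.

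Next, the index one cover of $R$ is cyclic of degree prime to $p$ and \'etale in codimension one. It is log canonical with trivial canonical class \cite[\S2.3]{Kol13}, and a small Cohen--Macaulay module over it is one over $R$.
\end{proof}

From now on $k$ is algebraically closed, $X=\Spec R$ and $K_X\sim0$.

\subsection{The model}
We use the following results of \cite{BMP23} for threefolds projective and birational over $X$. There are log resolutions carrying an ample exceptional divisor. The minimal model program with scaling runs and terminates for $\Q$-factorial dlt pairs. The base point free theorem holds for klt pairs.

\begin{Proposition}\label{model}
There is a projective birational morphism $\pi\colon Y\to X$, with $Y$ normal, that has the following properties. Write the reduced exceptional divisor as $D=\sum_{i=1}^sD_i=E+H$, where $E$ is the sum of the components lying over $\m$.
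\begin{enumerate}
\item $(Y,D)$ is dlt, $K_Y+D\sim0$, and every $D_i$ is $\Q$-Cartier.
\item There is an effective $\Q$-divisor $B$ with support $D$ such that $-B$ is ample.
\item There is an effective $\Q$-divisor $B_0$ with support $E$ such that $-B_0$ is nef.
\item No stratum of $H$ is contained in the closed fiber.
\end{enumerate}
\end{Proposition}
\begin{proof}
Take a log resolution $Z\to X$ which factors through the blowup of $\m$ and has an effective exceptional divisor $B_1$ with $-B_1$ ample. Write $\m\cO_Z=\cO_Z(-B_0)$, and let $\Theta$ be the reduced exceptional divisor. Then $K_Z+\Theta\sim G$ with $G$ effective and exceptional. We keep the same letters for pushforwards of divisors.

Choose a small rational $\delta>0$, so that $G-\delta B_0$ has positive coefficient along each component of $G$. Run the minimal model program for $(Z,\Theta-\delta B_0)$ with scaling of $-B_1$, and let $Y'$ be the result. On $Y'$ the divisor $G-\delta B_0$ is nef and exceptional, so the negativity lemma shows that $G$ has been contracted.

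For some $\epsilon_0>0$, the scheme $Y'$ is a minimal model of $(Z,\Theta-\delta B_0-\epsilon B_1)$ for all $0\leq\epsilon\leq\epsilon_0$. Fix a rational $0<\epsilon<\epsilon_0$ and put $B=\delta B_0+\epsilon B_1$. The corresponding pair is klt, so there is a contraction $Y'\to Y$ such that $-B$ is ample on $Y$. Since $\epsilon$ is interior to the interval, the contracted curves have degree zero against $B_0$. By the base point free theorem $-B_0$ descends to a nef divisor on $Y$.

Now $Y$ is the ample model of $G-B$, and $-B$ is ample on $Z$. Hence $Z\smallsetminus\Supp G\to Y$ is an open immersion. The log canonical centers of $(Y,D)$ are the images of the strata formed by components of $\Theta$ that do not occur in $G$. The generic points of these strata avoid $G$, so $(Y,D)$ is dlt. Property (4) holds on $Z$, because the closed fiber is a union of components of the snc divisor $\Theta$. It therefore holds on $Y$.

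Finally, $(Y,D-B)$ is klt. If some $D_i$ is not $\Q$-Cartier, replace $Y$ by the small modification on which $-D_i$ is relatively ample, and add a small multiple of $D_i$ to $B$. This modification is an isomorphism over the snc locus, so it preserves the properties already obtained. After finitely many steps (1) holds.
\end{proof}

Sections 2--5 use only the properties listed in Proposition \ref{model}. We need the following theorem of Bernasconi and Koll\'ar.

\begin{Theorem}[{\cite[Theorem 3.1]{BK23}}]\label{BK}
Let $(V,\Delta)$ be an excellent three-dimensional dlt pair with a dualizing complex, whose closed points have perfect residue fields of characteristic $p>5$. Then the components of $\lfloor\Delta\rfloor$ are normal, and $\cO_V(G)$ is Cohen--Macaulay for every $\Q$-Cartier Weil divisor $G$.
\end{Theorem}

If $D=0$ then $Y=X$ is Cohen--Macaulay, so we assume $D\neq0$. By \ref{model}(2) the closed fiber is contained in $D$. If $E\neq0$, then the closed fiber equals $E$ as a set. Indeed it is connected, and by \ref{model}(3) every complete curve meeting $E$ lies in $E$. When $H=0$ we take $B_0=B$.

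For a Weil divisor $G$ supported on $D$, Theorem \ref{BK} shows that
\begin{equation}\label{reflexive}
\cO_Y(G)/\cO_Y(G-D_i)\ \text{ is reflexive of rank one on }D_i.
\end{equation}
Put $C_i=(D-D_i)|_{D_i}$.

\begin{Lemma}\label{local}
We have $K_{D_i}+C_i\sim0$. The pair $(Y,D)$ is snc along $D$ outside a finite set $\mathsf S$ of closed points. Each point of $\mathsf S$ lies on only one $D_i$, and is a rational double point of it.
\end{Lemma}
\begin{proof}
All discrepancies of $(Y,D)$ are integers, so those with center outside the snc locus are nonnegative. A canonical surface pair with reduced boundary is regular, with regular boundary, at the points of the boundary, and has rational double points elsewhere \cite[Theorem 2.29]{Kol13}. Applying this to two-dimensional local rings of $Y$, we see that $(Y,D)$ is snc at the codimension one points of $D$. Adjunction now gives the first assertion.

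If $y\in D_i$ is not an snc point, then $(D_i,C_i)$ is canonical at $y$ by adjunction \cite[Lemma 4.8]{Kol13}. It remains to exclude the case where $D_i$ is regular at $y$. In that case, by \eqref{reflexive}, there is a local section $t$ of $\cO_Y(-D_i)$ such that $t^r$ generates $\cO_Y(-rD_i)/\cO_Y(-(r+1)D_i)$ for all $r$. If $rD_i$ is Cartier, Nakayama's lemma shows that $t^r$ generates $\cO_Y(-rD_i)$. So $D_i$ is Cartier and $Y$ is regular at $y$. Since $C_i$ is regular or empty at $y$, the pair is snc there, a contradiction.
\end{proof}

A superscript $\circ$ will mean that $\mathsf S$ has been removed. A \emph{triple point} is a point lying on three components of $D$.

\subsection{Vanishing}
The next lemma is used twice: for Kawamata--Viehweg vanishing, and for the obstruction groups in Section 5.

\begin{Lemma}\label{tensor}
Let $D_i\subseteq E$ with $C_i\neq0$. Let $T$ be the vector bundle on $D_i^\circ$ associated with $\Omega^1(\log C_i)$ by an algebraic representation of $\mathrm{GL}_2$. Let $G$ be a Weil divisor such that $-G-\epsilon C_i$ is pseudo-effective for some $\epsilon>0$. Then $H^0(D_i^\circ,T(G))=0$.
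\end{Lemma}
\begin{proof}
Run the $K$-minimal model program on the canonical surface $D_i$. Each step contracts a curve to a smooth point, because discrepancies increase. As $K_{D_i}\sim-C_i$, we end with a Mori fiber space $S$. The image $C\sim-K_S$ of $C_i$ lies in the smooth locus, and it is nodal because $(S,C)$ is log canonical. A nonzero section of $T(G)$ gives a nonzero section of the corresponding bundle on the smooth locus of $S$. The hypothesis on $G$ is preserved by pushforward.

Suppose $S$ is fibered over a curve. A general fiber $F\cong\mathbb P^1$ lies in the smooth locus and meets $C$ transversally in two points, since $p>2$. So $\Omega^1(\log C)|_F$ is an extension of $\cO_F$ by $\cO_F$, and $T|_F$ is trivial. As $G\cdot F<0$, there is no nonzero section.

Suppose $S$ has Picard number one. Let $F$ be the normalization of a component $C'$ of $C$. By the residue sequence and $\omega_C\cong\cO_C$, the bundle $\Omega^1(\log C)|_F$ is again an extension of $\cO_F$ by $\cO_F$. So $T|_F$ is filtered by trivial line bundles. A section vanishing to order exactly $a\geq0$ along $C'$ would give a nonzero section of $T(G-aC')|_F$. This is impossible since $(G-aC')\cdot C'<0$.
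\end{proof}

\begin{Lemma}\label{KVsurface}
Let $G$ be a Weil divisor on $D_i$ with $G\equiv K_{D_i}+\Delta+A$, where $0\leq\Delta\leq C_i$ and $A$ is ample. Then $H^j(D_i,\cO(G))=0$ for $j>0$.
\end{Lemma}
\begin{proof}
After decreasing $\Delta$ slightly, $(D_i,\Delta)$ is klt. If $D_i\subseteq H$, it maps onto a one-dimensional scheme, and the claim is Kawamata--Viehweg vanishing for excellent klt surfaces over a base of positive dimension \cite[Theorem 3.3]{Tan18}.

Let $D_i\subseteq E$, and let $\mu\colon S\to D_i$ be the minimal resolution, with reduced exceptional curve $N$. We claim that $(S,C_i+N)$ lifts to $W_2(k)$. The obstruction lies in the dual of $H^0(S,\Omega^1(\log(C_i+N))(-C_i))$. If $C_i\neq0$, this group vanishes by Lemma \ref{tensor}. If $C_i=0$, then $S$ is an abelian surface or a K3 surface. In the first case $N=0$ and $S$ lifts. In the second case $N$ has at most $21$ components, so each of its connected components has discriminant at most $22$. As $p>19$, the intersection matrix of $N$ is invertible modulo $p$, and the classes of its components in $H^1(S,\Omega^1)$ are independent. Since $H^0(S,\Omega^1)=0$ \cite{RS76}, the residue sequence gives $H^0(S,\Omega^1(\log N))=0$. This proves the claim.

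By \cite[Corollary 3.8]{Har98}, it follows that $H^j(S,K_S+\lceil A'\rceil)=0$ for $j>0$ and every ample $\Q$-divisor $A'$ with fractional part supported on $C_i+N$. Take for $A'$ the divisor $\mu^*(G-K_{D_i}-\Delta)$ minus a suitable small effective exceptional divisor. Then $R\mu_*\cO_S(K_S+\lceil A'\rceil)=\cO(G)$ by relative vanishing, and the lemma follows.
\end{proof}

\begin{Proposition}\label{KV}
Let $L$ be a numerically trivial line bundle on $Y$, and let $N$ be a nef $\Q$-divisor supported on $D$. Then $H^j(Y,L(\lceil N\rceil-D))=0$ for $j>0$.
\end{Proposition}
\begin{proof}
Put $G_t=\lceil N-tB\rceil-D$ for $t\geq0$. By Serre vanishing, $L(G_t)$ has no higher cohomology for $t$ large and divisible. We pass from $G_0$ to this divisor by removing one component at a time. A step $G\geq G-D_i$ occurs at some $t>0$, and there $G\equiv K_Y+\Delta+(N-tB)$ with $D_i\leq\Delta\leq D$. Since $N-tB$ is ample, $L(G)/L(G-D_i)$ has no higher cohomology by \eqref{reflexive} and Lemma \ref{KVsurface}.
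\end{proof}

\begin{Lemma}\label{depth}
Let $\cM\neq0$ be a maximal Cohen--Macaulay sheaf on $Y$. If $H^1(Y,\cM)=0$ and $H^j(Y,\sHom(\cM,\omega_Y))=0$ for $j>0$, then $H^0(Y,\cM)$ is a small Cohen--Macaulay $R$-module. In particular, this holds if $\cM$ is a numerically trivial line bundle with $H^1(Y,\cM)=0$.
\end{Lemma}
\begin{proof}
Let $F$ be the closed fiber. By duality $H^j_F(Y,\cM)=0$ for $j\leq2$. In the spectral sequence $H^a_\m(H^b(Y,\cM))\Rightarrow H^{a+b}_F(Y,\cM)$ the row $b=1$ is zero. Hence $H^a_\m(H^0(Y,\cM))=0$ for $a\leq2$. The last assertion follows from Proposition \ref{KV} with $N=0$.
\end{proof}

\section{Root stacks and thickenings}

In this section we assume $E\neq0$, and we describe the infinitesimal neighborhoods of $E$. Being reduced, $E$ is a projective scheme over $k$.

For positive integers $N=(N_1,\dots,N_s)$, put
\[
\cY_N=\Big[\Spec_Y\bigoplus_{a\in\Z^s}\cO_Y\big(\textstyle\sum_i\lfloor a_i/N_i\rfloor D_i\big)\Big/\mathbb G_m^s\Big].
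\]
Since the $D_i$ are $\Q$-Cartier, this is a tame stack, proper over $X$, with coarse space $c\colon\cY_N\to Y$. Over the snc locus it is the usual root stack \cite{Cad07}. A coherent sheaf on it is a finitely generated graded module over the displayed algebra, and the exact functor $c_*$ takes the part of degree zero. There are Cartier divisors $\cD_i$ with $N_i\cD_i=c^*D_i$, and
\[
c_*\cO\big(\textstyle\sum a_i\cD_i\big)=\cO_Y\big(\sum\lfloor a_i/N_i\rfloor D_i\big).
\]
Locally on $Y$, every vector bundle is a direct sum of the line bundles $\cO(\sum a_i\cD_i)$. We write $\cD=\cE+\cH$ for the sums corresponding to $D=E+H$, and put $\cG=\cE\cap\cH$. We write $\cE_N$ when the index matters.

For a vector bundle $\cV$, the sheaf $c_*\cV$ is Cohen--Macaulay by Theorem \ref{BK}. The identity $\lfloor a/n\rfloor+\lfloor(-a-1)/n\rfloor=-1$ and $\omega_Y\cong\cO_Y(-D)$ show that the natural pairing gives
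\begin{equation}\label{dual}
\sHom(c_*\cV,\omega_Y)\cong c_*(\cV^\vee(-\cD)).
\end{equation}

\begin{Lemma}\label{duality}
Let $\cF$ be a coherent sheaf on $\cE$ which is locally free on $\cE^\circ$. If $H^0(\cE^\circ,\cF^\vee(-\cH))=0$, then $H^2(\cE,\cF)=0$. For a line bundle $L$ on $\cG$, the space $H^1(\cG,L)$ is dual to $H^0(\cG,L^{-1})$.
\end{Lemma}
\begin{proof}
Locally on $E^\circ$ we can write $\cF=\cV|_\cE$. Apply \eqref{dual} to the resolution $0\to\cV(-\cE)\to\cV\to\cF\to0$. We find that the natural pairing identifies $\sHom(c_*\cF,\omega_E)$ with $c_*(\cF^\vee(-\cH))$ on $E^\circ$. By Serre duality, the dual of $H^2(\cE,\cF)$ is $\Hom(c_*\cF,\omega_E)$, which injects into the sections of this sheaf over $E^\circ$. The second assertion follows in the same way from the Koszul resolution of $\cO_\cG$.
\end{proof}

\begin{Lemma}\label{extend}
Let $\cW$ be a vector bundle on $n_0\cE$ such that $H^2(\cE,\sEnd(\cW|_\cE)(-n\cE))=0$ for all $n\geq n_0$. Then $\cW$ extends to a vector bundle on $\cY_N$. Moreover, if $\cV$ is a vector bundle on $\cY_N$ and $H^j(\cE,\cV(-n\cE)|_\cE)=0$ for all $n\geq0$, then $H^j(\cY_N,\cV)=0$.
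\end{Lemma}
\begin{proof}
The groups in the first hypothesis contain the obstructions to extending from $n\cE$ to $(n+1)\cE$. The powers of $\cO(-\cE)$ are cofinal with those of $\m\cO$. So the two assertions follow from Grothendieck's existence theorem for proper stacks \cite[Theorem 1.4]{Ols05} and from the theorem on formal functions.
\end{proof}

After scaling we may write $B_0=\sum_{D_i\subseteq E}D_i/m_i$ with positive integers $m_i$. Put $m_i=1$ for $D_i\subseteq H$. On $\cY_m$ the divisor $-\cE$ is then nef, and it is ample if $H=0$. It has degree zero on every component of $\cG$. Indeed, $-B_0$ is nef and has total degree zero on the closed fiber of each component of $H$.

\begin{Proposition}\label{layers}
Let $L$ be a numerically trivial line bundle on $E$, and work on $\cY_m$. Then $L$ extends to $Y$, and for $n\geq1$ the following hold.
\begin{enumerate}
\item $H^j(\cE,L(-n\cE-\cH))=0$ for $j>0$.
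\item The map $H^j(\cE,L(-n\cE))\to H^j(\cG,L(-n\cE))$ is onto for $j=0$ and bijective for $j>0$.
\item The dimension of $H^1(\cG,L(-n\cE))$ is the number of connected components of $\cG$ on which $L(-n\cE)$ is trivial.
\end{enumerate}
\end{Proposition}
\begin{proof}
Suppose first that $L$ extends to $Y$. We have $c_*\cO(-n\cE-\cH)=\cO_Y(\lceil-(n-1)B_0\rceil-D)$. So (1) follows from Proposition \ref{KV} applied for $n$ and $n+1$, and (2) follows from (1). On the reduced curve $\cG$, a line bundle of degree zero on all components has a nonzero section on a connected component exactly when it is trivial there. With Lemma \ref{duality} this gives (3).

The case $L=\cO$ shows that $H^2(\cE,\cO(-n\cE))=0$ for $n\geq1$. By Lemma \ref{extend}, every $L$ extends to $\cY_m$. The stabilizers at closed points act trivially on the extension, so it descends to $Y$.
\end{proof}

\begin{Definition}
A line bundle $L$ on $E$ of prime order $\ell\neq p$ is \emph{admissible} if $L^a(-n\cE)$ is nontrivial on every connected component of $\cG\subseteq\cY_m$, for all $n$ and all $a$ prime to $\ell$.
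\end{Definition}

\begin{Remark}\label{admissible}
A cyclic group has only finitely many torsion elements. Hence, for all large $\ell$, a line bundle of order $\ell$ is admissible as soon as it is nontrivial on every connected component of $E\cap H$. If $L$ is admissible and $\ell\nmid a$, then $H^j(\cE_m,L^a(-n\cE))=0$ for $j>0$ and $n\geq1$, by Proposition \ref{layers}.
\end{Remark}

\section{Modules of rank one}

In this section we find a numerically trivial line bundle $L$ on $Y$ with $H^1(Y,L)=0$ in three situations. By Lemma \ref{depth}, each gives a small Cohen--Macaulay module of rank one. The first proof uses the standard first-order argument of Brill--Noether theory.

\begin{Proposition}\label{empty}
Such an $L$ exists if $E=0$.
\end{Proposition}
\begin{proof}
The closed fiber has dimension at most one. Put $F=D\otimes_Rk$. Every line bundle on $F$ extends to $Y$. For $L$ numerically trivial, Proposition \ref{KV} gives $H^1(Y,L)=H^1(D,L)$, and $H^1(D,L)\otimes k=H^1(F,L)$. So it suffices to show that $H^1(F,L)=0$ for general $L\in\Pic^0(F)$.

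By \ref{model}(4), $D$ is regular at the generic points of $F$. Hence $F$ has only finitely many closed subschemes $Z$ of pure dimension one without embedded points. We claim that $\chi(\cO_Z)\geq0$ for each of them. Let $Z_i$ be the divisor that $Z$ defines on $D_i$, let $\mu$ be the minimal resolution of $D_i$, and put $Z_i'=\lfloor\mu^*Z_i\rfloor$. Relative vanishing gives $R\mu_*\cO(-Z_i')=\cO(-Z_i)$. The intersection form on a fiber is negative semidefinite, so
\[
\chi(\cO_{Z_i})=\chi(\cO_{Z'_i})=\tfrac12\big(Z_i\cdot C_i-(Z_i')^2\big)\geq\tfrac12Z_i\cdot C_i.
\]
At the closed point of a component $C$ of $D_i\cap D_j$, the cokernel of $\cO_Z\subseteq\bigoplus_i\cO_{Z_i}$ has length $\min\{Z_i\cdot C,Z_j\cdot C\}$. It is zero elsewhere, and the claim follows.

Choose $L$ so that, for each $Z$, the function $h^0$ on the smooth variety $\Pic^0(Z)$ is minimal at $L|_Z$. Then the sections of $L|_Z$ extend along all first-order deformations of $L|_Z$. So the cup product $H^0(Z,L)\otimes H^1(Z,\cO)\to H^1(Z,L)$ is zero. Dually, the composition $H^0(Z,L)\otimes\Hom(L|_Z,\omega_Z)\to H^0(Z,\omega_Z)$ is zero.

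If $H^1(F,L)\neq0$, there is a nonzero map $L\to\omega_F$. Its image is $L|_Z$ for one of the subschemes $Z$, and we obtain an injection $L|_Z\to\omega_Z$. Thus $H^1(Z,L)\neq0$. Since $\chi(L|_Z)\geq0$, the bundle $L|_Z$ has a nonzero section. Its image in $H^0(Z,\omega_Z)$ is nonzero, a contradiction.
\end{proof}

\begin{Proposition}\label{regular}
Such an $L$ exists if $E\neq0$ and $H^1(E,\cO_E)=0$.
\end{Proposition}
\begin{proof}
Work on $\cY_m$ and put $V_n=H^1(\cE,\cO(-n\cE))$. If every $V_n$ with $n\geq0$ is zero, take $L=\cO_Y$. Otherwise $H\neq0$. The sequence $0\to\omega_E\to\cO_E\to\cO_{E\cap H}\to0$ shows that $h^1(\cO_{E\cap H})\leq1$, so $\cG$ is connected by Lemma \ref{duality}. By Proposition \ref{layers}, the bundle $\cO(\cE)|_\cG$ has some finite order $\nu$. Moreover $V_n\cong k$ if $n$ is a positive multiple of $\nu$, and $V_n=0$ for all other $n\geq0$.

Choose a generator $e$ of $V_\nu$, and a section $t$ of $\cO_\cE(-\nu\cE)$ that does not vanish on $\cG$. Then $t^ae$ generates $V_{(a+1)\nu}$. The section $t$ lifts to a section $\tilde t$ of $\cO(-\nu\cE)/\cO(-2\nu\cE)$. The obstruction to lifting it one step further is $\gamma te$ for some $\gamma\in k$.

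Pick $\lambda\in k\smallsetminus\mathbb F_p\gamma$. The cocycle $1+\lambda e$ defines a line bundle on $(\nu+1)\cE$ with a trivialization on $\nu\cE$. As in Proposition \ref{layers}, it extends to a numerically trivial line bundle $L$ on $Y$. For $a\geq0$ we may view $\tilde t^a$ as a section of $L(-a\nu\cE)/L(-(a+1)\nu\cE)$. By the Leibniz rule, the obstruction to lifting it one step further is $(a\gamma\pm\lambda)t^ae$. This element generates $V_{(a+1)\nu}$. Therefore the first map in the exact sequence
\[
V_n\to H^1((n+1)\cE,L)\to H^1(n\cE,L)
\]
is zero for every $n$. By induction and the theorem on formal functions, $H^1(Y,L)=0$.
\end{proof}

\begin{Proposition}\label{notriple}
Such an $L$ exists if $E\neq0$ and $D$ has no triple point.
\end{Proposition}
\begin{proof}
By Proposition \ref{regular} we may assume $H^1(E,\cO_E)\neq0$. We claim that $\chi(\cO_E)\geq0$ and that $E$ has an admissible line bundle.

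If some $C_i$ is zero, then $D=E$ is an abelian surface and the claim is clear. Otherwise each component $D_i$ of $E$ is birationally ruled, and $C_i$ is a disjoint union of elliptic curves of total degree two on the ruling. Hence $C_i$ has at most two components, and the base of the ruling has genus at most one. Thus $\chi(\cO_E)=\sum\chi(\cO_{D_i})\geq0$, and the dual graph of $E$ is a cycle or a chain. For a cycle we have $H=0$, and gluing trivial bundles gives $k^*\subseteq\Pic(E)$.

Suppose the graph is a chain. If $D_i$ is not rational, each component $C$ of $C_i$ is \'etale over the base of the ruling, since $p>2$. So $H^1(\cO_{D_i})\to H^1(\cO_C)$ is bijective and $\Pic^0(D_i)\to\Pic^0(C)$ is an isogeny. If some component of $E$ were rational, the Mayer--Vietoris sequence would give $H^1(E,\cO_E)=0$. So none is rational, and for large $\ell$ we can glue line bundles of order $\ell$ along the chain. The result is admissible by Remark \ref{admissible}. This proves the claim.

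Let $L$ be admissible. It is nontrivial and numerically trivial, so $H^0(E,L)=0$. Also $H^2(E,L)$ is dual to $H^0(E,L^{-1}(-H))=0$. Therefore $h^1(E,L)=-\chi(\cO_E)\leq0$. Extend $L$ to $Y$. Remark \ref{admissible} and Lemma \ref{extend} give $H^1(Y,L)=0$.
\end{proof}

\section{Frobenius on the exceptional divisor}

In this section we treat the remaining case.

\begin{Theorem}\label{triple}
If $D$ has a triple point and $H^1(E,\cO_E)\neq0$, then $R$ has a small Cohen--Macaulay module.
\end{Theorem}

These hypotheses are in force for the rest of the section.

\subsection{The shape of $E$}
Let $D_i\subseteq E$ contain a triple point. Then $C_i$ has a node, and so contains a cycle of smooth rational curves. Such a cycle cannot lie in the fibers of a ruling, so $D_i$ is rational. Then $H^1(D_i,\cO(-C_i))=0$, and $C_i$ is connected. Since $E$ is connected, it follows that all its components are rational, with $C_i$ a cycle.

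Put $\Gamma=\bigcup_{D_i\subseteq E}C_i$. Let $\Sigma$ be the cell complex whose vertices are the triple points, whose edges are the components of $\Gamma$, and whose faces are the components of $E$. It is a compact connected surface, and its boundary circles correspond to the connected components of $E\cap H$. The sequence
\[
0\to\bigoplus_{D_i\subseteq E}\omega_{D_i}\to\cO_E\to\cO_\Gamma\to0
\]
gives $H^1(E,\cO_E)=H^1(\Sigma,k)$. As $p$ is odd, $H^1(\Sigma,\Z)\neq0$. A character $\pi_1(\Sigma)\to k^*$ defines a line bundle on $E$ that is trivial on every component.

Suppose $\Sigma$ is orientable with exactly one boundary circle. Then it has a connected double cover, and this has two boundary circles. The cover defines an \'etale double cover of $E$, which extends to $Y$ because $R$ is complete. We may replace $Y$ by this cover and $R$ by its ring of global functions. So we may assume that every boundary circle is nonzero in $H_1(\Sigma,\Q)$.

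Choose a primitive class $\xi\in H^1(\Sigma,\Z)$ which is nonzero on all boundary circles. For $\lambda\in k^*$, let $L_\lambda$ be the line bundle of the character $\lambda^\xi$. It is admissible when $\lambda$ has large prime order.

\subsection{The Frobenius sheaf}
Let $\cA\subseteq[\mathbb A^s_k/\mathbb G_m^s]$ be the zero locus of the product of those coordinates which correspond to components of $E$. The line bundles $\cO(D_i)|_{E^\circ}$, with their sections, define a morphism $E^\circ\to\cA$. The completed local rings of $E^\circ$ have the form $k[[x_1,x_2,x_3]]/(x_1\cdots x_a)$, with the equations of the $D_i$ among the $x_j$. So this morphism is smooth of relative dimension three. Let $\Omega$ be its bundle of relative differentials. Then $\det\Omega\cong\omega_E(H)\cong\cO$, and on each component of $E$ there is an exact sequence
\begin{equation}\label{residue}
0\to\Omega^1_{D_i^\circ}(\log C_i)\to\Omega|_{D_i^\circ}\to\cO\to0.
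\end{equation}
In particular, $\Omega$ is trivial on every component of $\Gamma$.

The stack $\cE_N^\circ$ is the base change of $E^\circ\to\cA$ along the map $\cA\to\cA$ that raises the $i$-th coordinate to the power $N_i$. So the relative Frobenius of $\cE_m^\circ$ over $\cA$ is a finite flat morphism of degree $p^3$
\[
\Phi\colon\cE_m^\circ\to\cE_{pm}^\circ.
\]
Here we suppress a twist by the Frobenius automorphism of $k$, which does not affect dimensions. We have $\Phi^*\cO(\cD_i)=\cO(\cD_i)$, and $\Phi^*L=L^p$ for $L\in\Pic(E)$.

Let $\cP$ be the reflexive extension of $\Phi_*\cO$ to $\cE_{pm}$. For every divisor $G=\sum a_i\cD_i$ we have
\begin{equation}\label{projection}
H^j(\cE_{pm},\cP\otimes L(G))=H^j(\cE_m,L^p(G)).
\end{equation}
Indeed, the pushforwards of the two sheaves to $E$ agree on $E^\circ$, and both are reflexive near $\mathsf S$, by \eqref{reflexive}.

\begin{Lemma}\label{split}
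We have $\cP^\vee\cong\cP$ and $\cP=\cO\oplus\cB$ with $\cB\neq0$. If $L$ is admissible, then for $j>0$
\begin{align*}
H^j(\cE_{pm},\cB\otimes L(-n\cE))&=0\quad\text{for }n\geq0,\\
H^j(\cE_{pm},\cB^\vee\otimes L^{-1}(-n\cE-\cH))&=0\quad\text{for }n\geq1.
\end{align*}
\end{Lemma}
\begin{proof}
Fix a generator $\sigma$ of $\det\Omega$. The Cartier operator gives a map $\tau\colon\Phi_*\cO\to\cO$, and the pairing $(f,g)\mapsto\tau(fg)$ is perfect. Both extend over $\mathsf S$ by reflexivity. The function $\tau(1)$ is constant. At a triple point we have $\sigma=u\,d\log x_1\wedge d\log x_2\wedge d\log x_3$ with $u$ a unit, and the value of $\tau(1)$ there is $u(0)^{1/p}\neq0$. So $\cO\to\cP$ splits.

Both $\cB$ and $\cB^\vee$ are summands of $\cP$. The assertions with $n\geq1$ therefore follow from \eqref{projection}, Remark \ref{admissible} and Proposition \ref{layers}(1). For $n=0$, formula \eqref{projection} gives
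\[
h^j(E,L^p)=h^j(E,L)+h^j(\cE_{pm},\cB\otimes L).
\]
The same holds for all powers of $L$. So the sequence $h^j(E,L^{p^e})$ is nondecreasing. It is also periodic, hence constant.
\end{proof}

\begin{Proposition}\label{nosections}
There is a finite set $\Lambda\subseteq k^*$ such that
\[
H^0\big(\cE_{pm}^\circ,\sEnd(\cP)\otimes L_\lambda(n\cE-\cH)\big)=0
\]
whenever $n\geq1$, or $n=0$ and $\lambda\notin\Lambda$.
\end{Proposition}
\begin{proof}
We may pull back by the faithfully flat map $\Phi$. The powers of the ideal of the diagonal filter $\Phi^*\Phi_*\cO$, and the quotients are the truncated symmetric powers of $\Omega$. So it suffices to treat finitely many bundles $T$, each associated with $\Omega$ by a representation of $\mathrm{GL}_3$. We must show that a section $t$ of $T\otimes L_\lambda^p(n\cE)$ on $\cE_m^\circ$ which vanishes on $\cG$ is zero.

We first show that $t$ vanishes on the reduced preimage of $\Gamma$. On each component of this curve, our bundle is a sum of copies of one line bundle of degree at most zero. So on each component $t$ is either zero or nowhere zero, and it is zero if the degree is negative. Since $\Gamma$ is connected, it is enough to find a single zero. There are three cases.
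\begin{itemize}
\item If $H\neq0$, then $t$ vanishes on $\cG$.
\item If $H=0$ and $n\geq1$, then all the degrees are negative, because $-\cE$ is ample.
\item If $H=0$ and $n=0$, then $T|_\Gamma$ is given by a finite-dimensional representation of the fundamental group of the one-skeleton of $\Sigma$. Only finitely many characters occur in it. Hence $(T\otimes L^p_\lambda)|_\Gamma$ has a nonzero section for only finitely many $\lambda$.
\end{itemize}

Now let $D_i\subseteq E$. If the restriction of $t$ over $D_i^\circ$ is nonzero, pushing it forward gives a nonzero section of $T(G)$ on $D_i^\circ$. Here $G$ is a Weil divisor with $G\equiv nB_0|_{D_i}-\Delta$, and $\Delta$ is effective with support equal to $C_i$, by the vanishing just proved. So $-G-\epsilon C_i$ is pseudo-effective for small $\epsilon$. By \eqref{residue}, $T|_{D_i^\circ}$ is filtered by bundles associated with $\Omega^1(\log C_i)$. This contradicts Lemma \ref{tensor}. As $\cE_m^\circ$ is reduced, $t=0$.
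\end{proof}

\subsection{Self-extensions at rational double points}
The sheaf $\cB$ need not be locally free over $\mathsf S$, and we correct this by taking iterated extensions.

Let $y\in\mathsf S$ lie on $D_i$, and let $A=\widehat\cO_{D_i,y}$. The divisor $D_i|_{D_i}$ defines a reflexive $A$-module $J$ of rank one and finite order $r$. Put $P=\bigoplus_{a=0}^{r-1}J^{(a)}$. By \eqref{reflexive}, a sheaf on $\cE_{pm}\times_E\Spec A$ is a collection of $pm_i$ graded modules over the Gorenstein ring $\bigoplus_{a\in\Z}J^{(a)}$. A graded maximal Cohen--Macaulay module over this ring is determined by its degree zero part $M$, the other parts being $\Hom_A(J^{(-a)},M)$. It is projective exactly when $M\in\add P$, that is, when $M$ is a direct sum of summands of $P$. A sequence of such modules is exact precisely when its degree zero part stays exact under $\Hom_A(P,-)$. We call such sequences \emph{$P$-exact}.

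\begin{Lemma}\label{rdp}
Let $M$ be a maximal Cohen--Macaulay $A$-module. For all sufficiently divisible $n$ there are $P$-exact sequences $0\to M_{a-1}\to M_a\to M\to0$, for $1\leq a\leq n$, with $M_0=0$ and $M_n\in\add P$.
\end{Lemma}
\begin{proof}
By taking direct sums, it suffices to find one such $n$. We use the following facts about rational double points \cite{AR87}. There are finitely many indecomposable maximal Cohen--Macaulay modules, and they form the vertices of an extended Dynkin diagram. For each nonfree one $N$ there is an almost split sequence $0\to N\to N'\to N\to0$, where $N'$ is the sum of the neighbors of $N$.

Let $\Xi$ be the set of indecomposables outside $\add P$. For $N\in\Xi$ the almost split sequence is $P$-exact. Since $A\notin\Xi$, the set $\Xi$ spans a union of Dynkin diagrams. Its Cartan matrix $C$ has an inverse with nonnegative entries.

The $P$-exact structure is that of graded maximal Cohen--Macaulay modules over a Gorenstein ring. So its syzygy functor $\operatorname{Syz}$ permutes $\Xi$. We check that it preserves each connected component of $\Xi$. Modulo maps factoring through $\add P$, the Hom modules have finite length. So every nonisomorphism between indecomposables is then a sum of composites of irreducible maps, and there are no nonzero maps between different components. But the almost split sequence gives a map $\operatorname{Syz}N\to N$ which is nonzero modulo $\add P$.

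For a module $Q$, let $[Q]\in\Q^\Xi$ record the multiplicities of its summands in $\Xi$. Let $K$ be the set of vectors $[Q]/n$, where $Q$ is an iterated $P$-exact extension of $n$ copies of $M$. We claim that
\begin{equation}\label{move}
v\in K,\quad f\in\Q^\Xi,\quad 0\leq f\leq v/2\qquad\Longrightarrow\qquad v-Cf\in K.
\end{equation}
Indeed, write $v=[Q]/n$ with $2nf$ integral. Form a self-extension of $Q$ which is almost split on $2nf_N$ copies of each $N$ and split on the remaining summands. It consists of $2n$ copies of $M$ and has class $2n(v-Cf)$.

Let $\Xi'$ be the union of the components of $\Xi$ that meet the support of $[M]$. Applying \eqref{move} repeatedly with $f=v/4$, we reach some $v\in K$ with support exactly $\Xi'$. Let $u$ be the vector equal to a rational $\epsilon>0$ on $\Xi'$ and to zero elsewhere, with $\epsilon$ so small that $u\leq v$. Then $f=C^{-1}(v-u)$ is nonnegative and supported on $\Xi'$. Along the segment from $v$ to $u$, all coordinates in $\Xi'$ are at least $\epsilon$. For large $h$ we may therefore apply \eqref{move} with $f/h$ a total of $h$ times. This shows that $u\in K$.

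So some iterated extension $Q$ has the form $Q_0\oplus P_0$, where $P_0\in\add P$ and $Q_0$ is a sum of copies of $\bigoplus_{N\in\Xi'}N$. Then $\operatorname{Syz}Q_0\cong Q_0$. Hence $Q$ has a $P$-exact self-extension that lies in $\add P$.
\end{proof}

\subsection{Construction of the module}
\begin{proof}[Proof of Theorem \ref{triple}]
We work on $\cY_{pm}$. Apply Lemma \ref{rdp} to each of the finitely many modules that describe $\cB$ at the points of $\mathsf S$. We get an integer $n_1$ and, over the completion at each $y\in\mathsf S$, a vector bundle filtered by $n_1$ copies of $\cB$. Choose $\lambda$ of prime order $\ell>n_1$, so large that $L=L_\lambda$ is admissible and $\Lambda$ contains no element of order $\ell$.

We construct sheaves $\cW_a$ on $\cE$, with $\cW_0=0$, and exact sequences
\[
0\to\cW_{a-1}\to\cW_a\to\cB\otimes L^a\to0\qquad(1\leq a\leq n_1)
\]
whose completions at the points of $\mathsf S$ are the steps of the chosen filtrations. Given $\cW_{a-1}$, consider the exact sequence
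\[
\Ext^1(\cB\otimes L^a,\cW_{a-1})\to H^0\big(\sExt^1(\cB\otimes L^a,\cW_{a-1})\big)\to H^2\big(\sHom(\cB\otimes L^a,\cW_{a-1})\big).
\]
The middle term is the sum of the local extension groups at the points of $\mathsf S$. On $\cE^\circ$, the dual of the sheaf in the last term is filtered by summands of $\sEnd(\cP)\otimes L^{a-b}$ with $0<a-b<\ell$. So the last term vanishes, by Lemma \ref{duality} and Proposition \ref{nosections}. The prescribed local classes therefore come from a global extension.

The sheaf $\cW=\cW_{n_1}$ is a vector bundle. On $\cE^\circ$, the bundle $\sEnd(\cW)$ is filtered by summands of the bundles $\sEnd(\cP)\otimes L^{a-b}$. The same two results give $H^2(\cE,\sEnd(\cW)(-n\cE))=0$ for $n\geq1$. By Lemma \ref{extend}, $\cW$ extends to a vector bundle $\cV$ on $\cY_{pm}$.

Since $\cE$ is Gorenstein and $\cB$ is maximal Cohen--Macaulay, $\cW^\vee$ is filtered by the sheaves $\cB^\vee\otimes L^{-a}$. Each $L^a$ is admissible, so Lemmas \ref{split} and \ref{extend} give
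\[
H^j(\cY_{pm},\cV)=0\quad\text{and}\quad H^j(\cY_{pm},\cV^\vee(-\cD))=0\qquad\text{for }j>0.
\]
By \eqref{dual}, Lemma \ref{depth} applies to $\cM=c_*\cV$.
\end{proof}

\section{Applications, examples and questions}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{reduction} we may assume that $k$ is algebraically closed and $K_R\sim0$. Take the model of Proposition \ref{model}. If $D=0$, then $R$ is Cohen--Macaulay. Otherwise one of Propositions \ref{empty}, \ref{regular} and \ref{notriple} or Theorem \ref{triple} applies.
\end{proof}

Perfectoid purity was introduced in \cite{BMP24} as a mixed characteristic version of F-purity. It is shown there that a normal perfectoid pure ring which is $\Q$-Gorenstein of index prime to $p$ is log canonical. We obtain the following analogue of Schoutens' theorem.

\begin{Corollary}\label{perfd}
Let $R$ be a three-dimensional complete normal local domain with perfect residue field of characteristic $p>19$. If $R$ is perfectoid pure and $\Q$-Gorenstein of index prime to $p$, then it has a small Cohen--Macaulay module.
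\end{Corollary}

The rings in Theorem \ref{main} can be far from Cohen--Macaulay.

\begin{Example}\label{example}
For every $g\geq1$, Koll\'ar \cite[Theorem 2]{Kol11} constructs an isolated complex log canonical threefold singularity from a closed orientable surface of genus $g$. It has trivial canonical class, and its second local cohomology has length $2g$. Spread it out together with a log resolution. For large $p$ we obtain a complete local ring $\tilde R$, flat over $W=W(\overline{\mathbb F}_p)$, with a section $V(I)$ and a log resolution $\tilde Z$ smooth over $W$. By generic freeness we may assume that $H^j_I(\tilde R)$ is zero for $j\leq1$, isomorphic to $W^{2g}$ for $j=2$, and flat over $W$ for $j=3$.

Choose $f\in I^2\smallsetminus p\tilde R$ annihilating $H^2_I(\tilde R)$, and put $R=\tilde R/(p-f)$. Then $R$ has dimension three, depth two and mixed characteristic, and $H^2_\m(R)\cong k^{2g}$. The equation $p=f$ cuts out a regular subscheme of $\tilde Z$. This is a log resolution of $\Spec R$ with the original discrepancies. So $R$ is an isolated log canonical singularity with $K_R\sim0$, and Theorem \ref{main} applies. For $g\geq2$ we have $\chi(\cO_E)=2-2g<0$, so the construction of Section 5 is the one that is used.
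\end{Example}

\begin{Remark}
The bound $p>19$ is used only in Lemma \ref{KVsurface}, when $D$ is a single K3 surface with rational double points. In every other case the proof works for $p>5$.
\end{Remark}

\begin{Question}
Does Theorem \ref{main} hold for all primes and all indices? Does it hold if we only assume that $(R,\Delta)$ is log canonical for some boundary $\Delta$?
\end{Question}

Our proof depends on the fact that the obstruction groups $H^2$ are dual to spaces of sections. This is special to dimension three.

\begin{Question}
Does every four-dimensional complete local domain that is F-pure, or log canonical, have a small Cohen--Macaulay module?
\end{Question}

\end{document}
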